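\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\I}[1]{\langle #1\rangle}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\covol}{covol}

\begin{document}

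\title[Random cuts and $L^2$--torsion]{Random cuts and lower bounds for the $L^2$--torsion of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lower bound for the $L^2$--torsion of a free-by-cyclic group $G_\phi$ in the spirit of Brock's volume estimate for fibered 3--manifolds. Up to a constant, $-\rho^{(2)}(G_\phi)$ is at least the number of times per period that the axis of $\phi$ in the free factor graph passes through translates of a fixed open set of directions. Nothing is assumed about the rest of the axis. We deduce that the $L^2$--torsion of a random free-by-cyclic group grows linearly.
\end{abstract}

\maketitle

\section{Introduction}

The $L^2$--torsion $\rho^{(2)}(G)$ is a real number attached to a suitable $L^2$--acyclic group $G$, and it is a candidate for the ``volume'' of $G$; see \cite{Luck02}. The model is the theorem of L\"uck--Schick \cite{LS99} that $-\rho^{(2)}(\pi_1M)=\operatorname{vol}(M)/6\pi$ for a finite volume hyperbolic 3--manifold $M$.

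When $M$ fibers over the circle, the size of its volume can be read from the monodromy. Brock \cite{Brock03} showed that it is comparable to the translation length on the pants graph. Thus every stretch of definite progress along the axis contributes a definite amount of volume, while a high power of a Dehn twist contributes a bounded amount. It follows that the volume of a random mapping torus grows linearly; see Maher \cite{Maher11}, and Viaggi \cite{Viaggi21} for a law of large numbers.

Now let $\FF$ be a free group of rank $n\geq 3$. For $\phi=[\Phi]\in\Out(\FF)$ consider the free-by-cyclic group
\[
G_\phi=\I{\FF,t\mid t^{-1}xt=\Phi(x)\text{ for }x\in\FF}.
\]
L\"uck \cite[Theorem~7.29]{Luck02} showed that $-\rho^{(2)}(G_\phi)\geq0$. Clay \cite{Clay17} gave an upper bound in terms of stretch factors. In \cite{Clay21} he showed that $-\rho^{(2)}(G_\phi)>0$ under a hypothesis on $\phi$ called the chain flare condition. Robinson Arrieta \cite{RA26} has since shown that this condition fails for all representatives on the rose of atoroidal irreducible automorphisms. In this paper we use a different method, which gives an unconditional estimate of the \emph{size} of the torsion in terms of the geometry of the monodromy.

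Let $\calF$ be the free factor graph of $\FF$. It is hyperbolic, and $\phi$ acts loxodromically if and only if it is fully irreducible \cite{BF14}. In that case let $\xi(\phi)=(\xi_-(\phi),\xi_+(\phi))$ be its pair of fixed points in $\bd\calF$. Points of $\bd\calF$ are classes of arational trees \cite{BR15,Ham12}. We call a point \emph{free} if $\FF$ acts freely on its trees; the other points come from laminations on surfaces. The fixed points of an atoroidal fully irreducible element are free. For $V\subseteq\bd\calF\times\bd\calF$ set
\[
N_V(\phi)=\#\bigl\{\I{\phi}\alpha\in\I{\phi}\backslash\Out(\FF)\bigm|\alpha^{-1}\xi(\phi)\in V\bigr\}.
\]
Thinking of $V$ as a flow box, this is the number of times that the closed geodesic of $\phi$ crosses it.

\begin{theorem}\label{th:main}
Every pair of distinct free points of $\bd\calF$ has an open neighborhood $V\subseteq\bd\calF\times\bd\calF$ for which there is a $c>0$ such that
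\[
-\rho^{(2)}(G_\phi)\geq c\,N_V(\phi)
\]
for all fully irreducible $\phi\in\Out(\FF)$.
\end{theorem}

Between crossings the axis may do anything. In particular it may twist arbitrarily much and go arbitrarily far into the thin part of Outer space. Applied to the pair $\xi(\phi)$ itself, the theorem shows that the torsion is non-zero for every atoroidal fully irreducible $\phi$. Its real content is that $c$ does not depend on $\phi$. This determines the order of magnitude of the torsion of a typical free-by-cyclic group.

\begin{theorem}\label{th:random}
Let $\mu$ be a probability measure on $\Out(\FF)$ with finite first moment in a word metric. Suppose that the semigroup generated by its support is a subgroup that acts non-elementarily on $\calF$ and contains an atoroidal fully irreducible element. Let $w_m$ be the position of the $\mu$--random walk after $m$ steps. Then there is a $K\geq1$ such that, with probability tending to $1$,
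\[
m/K\leq-\rho^{(2)}(G_{w_m})\leq Km.
\]
\end{theorem}

We also obtain a two-sided estimate of Brock's type for a family with unbounded twisting. Let $D$ be the Dehn twist that sends $s_1$ to $s_1s_2$ and fixes the other elements of a basis $s_1,\dots,s_n$.

\begin{theorem}\label{th:twist}
Let $\psi\in\Out(\FF)$ be atoroidal and fully irreducible. There are $N,K\geq1$ such that every $\phi=\psi^{k_1}D^{l_1}\cdots\psi^{k_m}D^{l_m}$ with $k_i,\abs{l_i}\geq N$ is fully irreducible and satisfies
\[
\ell_\calF(\phi)/K\leq-\rho^{(2)}(G_\phi)\leq K\ell_\calF(\phi),
\]
where $\ell_\calF$ is the translation length on $\calF$. Moreover $\ell_\calF(\phi)$ is comparable to $\sum k_i$, independently of the $l_i$.
\end{theorem}

We mention two related works. Hughes--L\"uck \cite{HL25} prove vanishing results and decomposition formulas for the $L^2$--torsion of automorphisms of many groups. Gupta--Lazarovich \cite{GL26} prove that free-by-cyclic groups with infinite order monodromy are finite index rigid, which is one of the consequences expected from a theory of volume.

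\subsection{Outline of the proof}

The torsion is the growth rate of a quantity $W(T,\phi^kT)$, where $W(T_0,T_1)$ measures the distance between the $L^2$--norms that two Cayley trees put on 1--chains (Proposition~\ref{prop:formula}). This step uses the Brown measure and the work of Haagerup--Schultz \cite{HS09}, as does \cite{Clay21}.

To bound $W(T_0,T_1)$ from below, we start with a subspace $Z$ that is simple in $T_0$. Its arithmetic height in $T_1$ is at most $W(T_0,T_1)+\log2$. We cut $T_1$ at a very sparse random set of edges and let $\sigma$ multiply each component by a random sign. Then we replace $Z$ by $Z\cap\sigma Z$ or by $Z+\sigma Z$, according to a coin toss, and repeat. The subspaces $Z$ and $\sigma Z$ have equal heights and are congruent modulo $2$. By Schmidt's inequality, the height drops on average by a fixed multiple of the change in dimension. Hence $W(T_0,T_1)$ bounds the total distance that the subspace travels (Proposition~\ref{prop:height}). The use of a congruence between conjugates to bound a height is familiar from work on Lehmer's problem, such as \cite{AD00}.

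It remains to make the subspace travel. Each crossing of $V$ singles out a range of densities for the accumulated cuts. Before that range, the subspace is still almost invariant under random signs defined on $T_0$. If it hardly moved during that range, then it would also be almost invariant under random signs on $T_1$. Proposition~\ref{prop:gap} shows that it cannot be both. Since distance travelled is never negative, the rest of the axis cannot undo the gain.

\subsection{Organization of paper}

Section~\ref{sec:trees} collects the facts about trees that we need, and Section~\ref{sec:torsion} relates the torsion to $W$. Section~\ref{sec:process} introduces the cutting process. Section~\ref{sec:gap} rules out subspaces that are almost invariant under both kinds of signs. Theorem~\ref{th:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:apply} contains the proofs of Theorems~\ref{th:random} and~\ref{th:twist}, and a remark on what remains open.

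\section{Trees and windows}\label{sec:trees}

In this section we describe how two distant Cayley trees look from a basis that lies between them.

\subsection{Background}\label{subsec:background}

Let $\overline{cv}$ be the space of minimal very small $\FF$--trees, topologized by translation length functions $\norm{\cdot}_T$. Its projectivization $\overline{CV}$ is compact. A \emph{rose tree} is the Cayley tree $T_S$ of a basis $S$, with oriented unit edges $(g,gs)$. Choosing a base vertex identifies the vertex set with $\FF$; changing the base vertex conjugates $S$. We write $\phi T_S=T_{\Phi(S)}$. All arcs are compact and non-degenerate.

A tree is \emph{indecomposable} if, for any arcs $I$ and $I'$, there are $h_1,\dots,h_r\in\FF$ such that $I'\subseteq\bigcup h_iI$ and each $h_iI\cap h_{i+1}I$ is an arc. Such a tree has dense orbits. We use the following results.

\begin{enumerate}[label=(T\arabic*)]
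\item\label{t:gromov} If $T_i\to T$ in $\overline{cv}$ and $o\in T$, then there are $o_i\in T_i$ with $d(o_i,go_i)\to d(o,go)$ for all $g\in\FF$ \cite{Paulin89}.
\item\label{t:bbt} (Bounded cancellation.) Let $T$ be a based rose tree in which each $s\in S$ moves the base vertex by at most $a$. The natural map $T_S\to T$ sends each segment or line into the $na$--neighborhood of the corresponding segment or line of $T$ \cite[Lemma~3.1]{BFH97}.
\item\label{t:short} If $T\in\overline{cv}$ has dense orbits and $o\in T$, then there are bases $S'$ for which $\sum_{s\in S'}d(o,so)$ is arbitrarily small \cite[Section~2]{LL03}.
\item\label{t:boundary} Suppose that the projections to $\calF$ of a sequence of rose trees converge to $\xi\in\bd\calF$. Then every accumulation point of the sequence in $\overline{CV}$ is an arational tree representing $\xi$ \cite{BR15}. Arational trees are indecomposable \cite{Rey12}.
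\end{enumerate}

\subsection{Windows}\label{subsec:windows}

Fix a basis $S$, and free arational trees $T_-$ and $T_+$ that represent distinct points of $\bd\calF$. Fix points $o_\pm\in T_\pm$ and scale the trees so that $d(o_\pm,so_\pm)<1$ for $s\in S$.

\begin{lemma}\label{lem:transverse}
There is a $C\geq1$ such that $\norm{g}_{T_S}\leq C(\norm{g}_{T'}+\norm{g}_{T''})$ for all $g\in\FF$ and all $(T',T'')$ in a neighborhood of $(T_-,T_+)$.
\end{lemma}

\begin{proof}
The pairing between trees and currents is continuous \cite{KL09} and the space of projective currents is compact. So it suffices to show that no non-zero current pairs to zero with both $T_-$ and $T_+$. The support of such a current lies in both dual laminations $L(T_\pm)$ \cite{KL10}, and it has no isolated non-periodic leaves. By \cite[Proposition~4.2]{BR15} it is the minimal sublamination of $L(T_+)$. Then $L(T_-)=L(T_+)$ by \cite[Corollary~4.3]{BR15}, so the two trees represent the same point.
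\end{proof}

We say that rose trees $(T_0,T_1)$ are \emph{sufficiently close to $(T_-,T_+)$ at scales $(b,a)$} if $b^{-1}T_0$ and $a^{-1}T_1$ lie in sufficiently small neighborhoods of $T_-$ and $T_+$. By \ref{t:short}, this forces $a$ and $b$ to be as large as we like. By \ref{t:gromov}, we can choose base vertices so that the word lengths $\abs{g}_0/b$ and $\abs{g}_1/a$ approximate $d(o_-,go_-)$ and $d(o_+,go_+)$ as well as we like on any given finite set. We always make such a choice. Then $\abs{s}_0\leq b$ and $\abs{s}_1\leq a$ for $s\in S$, and for all $g\in\FF$
\begin{gather}
\norm{g}_{T_S}\leq C\bigl(\norm{g}_{T_0}/b+\norm{g}_{T_1}/a\bigr),\label{eq:cyclic}\\
\abs{g}_S\leq C\bigl(\abs{g}_0/b+\abs{g}_1/a+2\bigr).\label{eq:based}
\end{gather}
The second inequality follows from the first, since appending a letter makes any word cyclically reduced.

Every arc of $T_+$ is the part of some segment $[go_+,ho_+]$ between two parameters $r$ and $r'$. Fixing such descriptions equivariantly, we define its \emph{copy} in $T_1$ to be the part of $[g,h]$ between $ra$ and $r'a$, rounded to vertices. The length of the overlap of two such arcs is a continuous function of the distances among four orbit points. So for finitely many given arcs, the overlaps of the copies have approximately $a$ times the original lengths. We denote an arc and its copy by the same symbol.

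\subsection{Spreading an arc}

For a finitely supported probability measure $\lambda$ on $\FF$, let $\norm{\lambda}$ be its norm in the regular representation.

\begin{lemma}\label{lem:spread}
Given finitely many arcs $I_u\subset T_+$ and $\theta>0$, there are an arc $I$ and finitely supported probability measures $\lambda_u$ such that $\norm{\lambda_u}\leq\theta$ and $\gamma I\subseteq I_u$ for all $\gamma\in\supp\lambda_u$.
\end{lemma}

\begin{proof}
By indecomposability, every arc has a subarc that can be translated into any other given arc. Fix $u$ and disjoint arcs $K_1,K_2,\dots$ in $I_u$. Choose nested arcs $I^1\supseteq I^2\supseteq\cdots$ and elements $\gamma_i$ with $\gamma_iI^i\subseteq K_i$. Let $x\in\bigcap I^i$. The points $\gamma_ix$ are distinct and lie in $I_u$. The action is free, so an orbit of a cyclic subgroup meets $I_u$ in a finite set. Hence $\gamma_2\gamma_1^{-1}$ and $\gamma_i\gamma_1^{-1}$ fail to commute for some $i$, and so they freely generate a free group. By Kesten's theorem, the uniform measure on $\{\gamma_1,\gamma_2,\gamma_i\}$ has norm equal to an absolute constant less than $1$. It moves $I^i$ into $I_u$.

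Repeat this construction inside $I^i$, and convolve the measures, until the norm is at most $\theta$. This gives an arc and a measure for each $u$. Finally take an arc $I$ that has a translate in each of these arcs, and translate the measures accordingly.
\end{proof}

After shrinking $I$ at both ends, the inclusions $\gamma I\subseteq I_u$ also hold for the copies in $T_1$.

\section{$L^2$--torsion of free-by-cyclic groups}\label{sec:torsion}

In this section we express the torsion as a translation length.

\subsection{Chains and cycles}\label{subsec:chains}

For a rose tree $T$, let $C(T)\cong L^2(\FF)^n$ be the space of square summable 1--chains. The subspace $\ker\bd$ of \emph{cycles} has von Neumann dimension $n-1$. If $T$ and $T'$ are based rose trees, sending each edge of $T$ to the path in $T'$ with the same endpoints defines an isomorphism $J\colon C(T)\to C(T')$. It is given by a matrix in $\mathrm{GL}_n(\ZZ[\FF])$, the Fox Jacobian of the change of basis. We use these maps to identify all the spaces $C(T)$, remembering that their inner products differ.

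A cycle determines a finitely additive measure of total mass zero on the clopen subsets of $\bd\FF$. Its coefficient on an edge is the measure of the set of ends in front of that edge. The map $J$ preserves this measure. In particular, the identification of cycles does not depend on the base vertices.

\subsection{The torsion as a translation length}

For based rose trees set
\[
W(T,T')=\tr\log^+\abs{J}.
\]
The singular value inequalities of \cite[Theorem~4.2]{FK86} give $W(T,T'')\leq W(T,T')+W(T',T'')$.

\begin{proposition}\label{prop:formula}
For $\phi=[\Phi]$ we have
\[
-\rho^{(2)}(G_\phi)=\lim_{k\to\infty}\tfrac1kW(T_{\Phi^k(S)},T_S)=\lim_{k\to\infty}\tfrac1kW(T_S,T_{\Phi^k(S)}).
\]
If $\Phi=\Phi_1\cdots\Phi_m$, then $-\rho^{(2)}(G_\phi)\leq\sum_iW(T_{\Phi_i(S)},T_S)$.
\end{proposition}

\begin{proof}
Let $L$ be right multiplication by $tJ(\Phi)$ on $L^2(G_\phi)^n$, where $J(\Phi)$ is the Fox Jacobian, and let $\mu_L$ be its Brown measure. Then
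\[
-\rho^{(2)}(G_\phi)=\log\det(1-L)=\int\log\abs{1-z}\,d\mu_L;
\]
see \cite[Theorem~7.29]{Luck02} and \cite[Sections~3 and~4]{Clay21}. The trace preserving automorphisms given by $t\mapsto e^{i\theta}t$ show that $\mu_L$ is rotation invariant. By Jensen's formula, the integral equals $\int\log^+\abs{z}\,d\mu_L$.

Haagerup--Schultz \cite[Theorem~8.1]{HS09} show that $\abs{L^k}^{1/k}$ converges strongly to an operator whose distribution is that of $\abs{z}$ under $\mu_L$. Since $L^k$ is right multiplication by $t^kJ(\Phi^k)$, the first equality follows. The second is the first applied to $\phi^{-1}$, because $G_{\phi^{-1}}\cong G_\phi$. The last assertion follows from the triangle inequality.
\end{proof}

\section{The cutting process}\label{sec:process}

In this section we construct a sequence of subspaces whose total movement is bounded in terms of $W(T_0,T_1)$.

\subsection{Random subspaces}

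All random objects below are defined equivariantly over a probability space $\Omega$ with a measure preserving action of $\FF$. The bounded random operators on $C(T)$ form a finite von Neumann algebra, namely the $n\times n$ matrices over $L^\infty(\Omega)\rtimes\FF$. The trace is the expected sum of the diagonal entries over the $n$ edges $(1,s)$. Thus a random closed subspace has a dimension, and a random operator has a rank and a Hilbert--Schmidt norm $\norm{\cdot}_2$. These are numbers, not random variables. Sums and images of subspaces are always replaced by their closures.

An object is a \emph{factor of iid} if it is an equivariant function of independent identically distributed labels on $\FF$. The representation of $\FF$ on the mean zero functions of such labels is a multiple of the regular representation.

For random subspaces $Y,Y'$ and an invertible random operator $g$, set
\[
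\dist(Y,Y')=\dim(Y+Y')-\dim(Y\cap Y'),\qquad\delta_g(Y)=\tfrac12\dist(Y,gY).
\]
So $\delta_g(Y)$ is the codimension of $Y\cap g^{-1}Y$ in $Y$. The function $\dist$ is a metric that is preserved by invertible operators. We have
\begin{gather}
\delta_{gh}(Y)\leq\delta_g(Y)+\delta_h(Y),\qquad\abs{\delta_g(Y)-\delta_h(Y)}\leq\rk(g-h),\label{eq:op}\\
\abs{\delta_g(Y)-\delta_g(Y')}\leq\dist(Y,Y'),\label{eq:lip}\\
\delta_g(Y\cap Y')+\delta_g(Y+Y')\leq\delta_g(Y)+\delta_g(Y').\label{eq:sub}
\end{gather}
The last inequality holds because $(Y\cap Y')+g(Y\cap Y')\subseteq(Y+gY)\cap(Y'+gY')$.

\subsection{Sign operators}

Let $T$ be a rose tree and $p>0$. \emph{Cut} each edge independently with probability $1-e^{-p}$. The \emph{blocks} are the components that remain after removing the interiors of the cut edges. An edge \emph{belongs} to the block of its initial vertex. Give the blocks independent uniform signs. The \emph{sign operator of intensity $p$} on $T$ multiplies each edge by the sign of the block to which it belongs.

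The sign changes across each edge independently with probability $(1-e^{-p})/2$. Hence intensities add when independent sign operators are multiplied. Also, up to a global sign, a sign operator is a factor of iid.

Let $\sigma$ be a sign operator of intensity $p$ on a based rose tree $T$, and let $S'$ be any basis. The \emph{rounding} of $\sigma$ to $S'$ is the diagonal operator $\sigma'$ on $C(T_{S'})$ that multiplies each edge by the sign of its initial vertex. It agrees with $\sigma$ on each edge of $T_{S'}$ whose path in $T$ is uncut. Therefore
\begin{equation}\label{eq:round}
\rk(\sigma-\sigma')\leq p\sum_{s\in S'}\abs{s}_T.
\end{equation}

\subsection{Heights}\label{subsec:heights}

Fix based rose trees $T_0$ and $T_1$, and $p>0$. Let $Z_0$ be the space of cycles of $T_0$ supported on the first two orbits of edges. It has dimension $1$, and we regard it as a subspace of $C(T_1)$. Let $\sigma_0,\sigma_1,\dots$ be independent sign operators of intensity $p$ on $T_1$. According to the toss of a fair coin, define
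\[
Z_{j+1}=Z_j\cap\sigma_jZ_j\qquad\text{or}\qquad Z_{j+1}=Z_j+\sigma_jZ_j.
\]
The coins are not part of $\Omega$, and $\bE$ denotes the average over the coins. For each outcome of the coins, $Z_j$ is a random subspace that is a factor of iid. Set
\[
d_j=\delta_{\sigma_j}(Z_j)=\dist(Z_j,Z_{j+1}).
\]

\begin{proposition}\label{prop:height}
For every $p>0$ we have $\displaystyle\sum_j\bE d_j\leq2+\frac{2}{\log2}W(T_0,T_1)$.
\end{proposition}

\begin{proof}
We begin in finite dimensions. The \emph{height} of a subspace $Z\subseteq\QQ^M$ is $h(Z)=\log\covol(Z\cap\ZZ^M)\geq0$. Let $\sigma$ be a diagonal matrix of signs. Put $\Lambda=Z\cap\ZZ^M$, $r=\dim Z$ and $r+d=\dim(Z+\sigma Z)$. Schmidt's inequality (see \cite[Chapter~I, Lemma~8A]{Schmidt91} and its proof) gives
\[
\covol(\Lambda\cap\sigma\Lambda)\covol(\Lambda+\sigma\Lambda)\leq\covol(\Lambda)\covol(\sigma\Lambda)=\covol(\Lambda)^2.
\]
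Indeed, after projecting orthogonally to $\Lambda\cap\sigma\Lambda$, this is Hadamard's inequality. The reduction of $\Lambda+\sigma\Lambda$ modulo $2$ equals that of $\Lambda$, and so has dimension $r$. The reduction of $(Z+\sigma Z)\cap\ZZ^M$ has dimension $r+d$. So the first lattice has index at least $2^d$ in the second, and
\begin{equation}\label{eq:schmidt}
h(Z\cap\sigma Z)+h(Z+\sigma Z)\leq2h(Z)-d\log2.
\end{equation}

Now fix $k$. The signs of $\sigma_0,\dots,\sigma_{k-1}$ define an invariant measure on $(\{\pm1\}^k)^\FF$. As $\FF$ is free, this is a weak limit of periodic measures \cite{Bowen03}. Taking products with finite quotients of $\FF$, we obtain finite $\FF$--sets $X$, each with $k$ sign functions, that are asymptotically free and whose local statistics converge to this measure. Run the same process in $\QQ^{nX}$. Its initial subspace is the image under the integral matrix $J_X$ of the cycle space of a graph with $2\abs{X}$ edges. The squared covolume of the cycle lattice is the number of maximal forests in that graph, which is at most $4^{\abs X}$. So the initial height is at most $\abs{X}\log2+\operatorname{Tr}\log^+\abs{J_X}$. After division by $\abs X$, this converges to $\log2+W(T_0,T_1)$. By \eqref{eq:schmidt}, the expected height drops at each step by at least $\frac12\log2$ times the expected change in dimension.

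It remains to check that dimensions divided by $\abs{X}$ converge to von Neumann dimensions. Every subspace in the process has the form $B(\ker A)$, where $A$ and $B$ are matrices over the ring generated by $\FF$ and the sign functions. This class is closed under images and sums. The intersection of $B(\ker A)$ and $B'(\ker A')$ is the image under $(x,x')\mapsto Bx$ of the solutions of $Ax=0$, $A'x'=0$, $Bx=B'x'$. In the von Neumann setting, that equality follows by counting dimensions. Finally,
\[
\dim B(\ker A)=\dim\ker A-\dim(\ker A\cap\ker B).
\]
The normalized nullities of these integral matrices converge by L\"uck approximation \cite{Luck94,EL10}.
\end{proof}

\begin{lemma}\label{lem:dimension}
If $p$ is small enough, depending on $T_0$ and $T_1$, then with probability at least $3/4$ over the coins we have $3/4\leq\dim Z_j\leq5/4$ for all $j$.
\end{lemma}

\begin{proof}
Let $\sigma$ be one more independent sign operator of intensity $p$ on $T_1$, so that $d_j=\delta_\sigma(Z_j)$. It commutes with $\sigma_j$, so by \eqref{eq:sub} the sequence $d_j$ is a non-negative supermartingale. The cycles in $Z_0$ that vanish on all edges of $T_0$ whose path in $T_1$ is cut form a $\sigma$--invariant subspace. Hence $d_0\to0$ as $p\to0$.

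The sequence $\dim Z_j$ is a martingale with initial value $1$ and increments $\pm d_j$. Stop it the first time that $d_j>\sqrt{d_0}$. This ever happens with probability at most $\sqrt{d_0}$. The stopped martingale has variance at most $\sqrt{d_0}\sum_j\bE d_j$, which tends to $0$ with $p$ by Proposition~\ref{prop:height}. Apply Doob's inequality.
\end{proof}

\section{No subspace is invariant under both sign operators}\label{sec:gap}

This section contains the geometric part of the argument. We use the setting of Section~\ref{subsec:windows}.

\begin{proposition}\label{prop:gap}
There are $q,p_*,\epsilon>0$ such that the following holds whenever $(T_0,T_1)$ is sufficiently close to $(T_-,T_+)$ at scales $(b,a)$. Let $Y\subseteq C(T_1)$ be a factor of iid with
\[
3/4\leq\dim Y\leq5/4\quad\text{and}\quad\dim\bd Y\leq1/8.
\]
Let $\tau$ be a sign operator on $T_0$ of intensity $q/b$, and let $\sigma$ be a sign operator on $T_1$ of intensity between $p_*/a$ and $2p_*/a$. If $Y$, $\sigma$ and $\tau$ are independent, then
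\[
\delta_\sigma(Y)+\delta_\tau(Y)\geq\epsilon.
\]
\end{proposition}

The idea is as follows. A cycle confined to one block of $\tau$ runs along long unbranched arcs of $T_1$. The blocks of $\sigma$ chop these arcs into short pieces. There are so many such pieces that $Y$ cannot contain them all.

The proof occupies the rest of this section. Every constant and every finite set chosen in it depends only on $S$, $T_\pm$ and $o_\pm$. The required closeness is chosen last. We write $A$ for blocks of $\sigma$ and $B$ for blocks of $\tau$, and $\sigma_A$ and $\tau_B$ for their signs.

\subsection{The blocks of $\tau$ as seen in $T_1$}

Let $H_B\subseteq T_S$ and $K_B\subseteq T_1$ be the unions of the lines that have both ends in $\bd B$. By Section~\ref{subsec:chains}, a cycle that is supported in $B$ in $T_0$ is supported in $H_B$ in $T_S$, and in $K_B$ in $T_1$.

Set $r=2C(4n+4)$ and let $\Sigma\subset\FF$ be the ball of radius $r$ for $S$. Suppose that $\abs{g^{-1}h}_1\leq(2n+2)a$ and $\ell=\abs{g^{-1}h}_S>r$. Remove $\lfloor nb\rfloor$ edges from each end of the segment $[g,h]\subset T_0$. By \eqref{eq:based}, at least $b\ell/2C$ edges remain. Call $g$ \emph{tame} if, for every such $h$, one of the remaining edges is cut. Choose $q$ so that
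\[
\sum_{\ell>r}(2n)^\ell e^{-q\ell/2C}\leq\frac1{8n}.
\]
Then each $g$ is tame with probability at least $1-1/8n$. By \ref{t:bbt}, every vertex of $H_B$ is within $nb$ of the subtree $B$ in $T_0$. Therefore:
\begin{equation}\label{eq:tame}
\text{if $g$ is tame, $g,h\in H_B$ and $\abs{g^{-1}h}_1\leq(2n+2)a$, then $h\in g\Sigma$.}
\end{equation}

Choose $n<r_1<r_2<n+1$ so that $[r_1,r_2]$ contains no Gromov product $(uo_+\cdot vo_+)_{o_+}$ with $u,v\in\Sigma$. For each $u\in\Sigma$ with $d(o_+,uo_+)>r_2$, let $I_u$ be the part of $[o_+,uo_+]$ between the parameters $r_1$ and $r_2$. In $T_1$, the convex hull of $\Sigma$ meets the corresponding annulus about the base vertex in the union of the arcs $I_u$. It has no branch points there.

\begin{lemma}\label{lem:arcs}
Let $g\in H_B$ be tame, and let $x$ be a cycle supported in $B$. Then $K_B$ has no branch point on any $gI_u$, and $x$ is constant along each $gI_u$. If $e$ is an edge of $T_S$ at $g$, then the coefficient $x(e)$ is a sum of these constants with coefficients in $\{0,\pm1\}$.
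\end{lemma}

\begin{proof}
The tree $K_B$ is covered by the paths in $T_1$ of the edges of $H_B$, and these have length at most $a$. By \eqref{eq:tame}, the part of $K_B$ within $(n+1)a$ of $g$ lies in the convex hull of $g\Sigma$. This proves the first two assertions. By \ref{t:bbt}, a half-tree of $T_1$ at distance more than $na$ from $g$ has all of its ends on one side of $e$. This proves the last.
\end{proof}

\subsection{Arcs that are detected by $Y$}

Using \ref{t:short}, choose a basis $S'$ with $q\sum_{s\in S'}d(o_-,so_-)<1/8$. Let $Y_0$ consist of the cycles in $Y$ that vanish on every edge of $T_{S'}$ whose path in $T_0$ is cut. Then $\dim Y_0\geq1/2$. We give $Y_0$ the norm of $C(T_{S'})$, and we let $P$ be the orthogonal projection of $C(T_{S'})$ onto $Y_0$.

For $x\in Y_0$, let $x_B$ be the restriction of $x$ to the edges of $T_{S'}$ whose path in $T_0$ lies in $B$. It is a cycle supported in $B$, and $\tau x=\sum_B\tau_Bx_B$. For tame $g\in H_B$, let $f_{g,B,u}$ be the functional on $Y_0$ that sends $x$ to the value of $x_B$ along $gI_u$.

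\begin{lemma}\label{lem:detect}
There are constants $c_1,c_2>0$ such that, for some $u$, the random set
\[
\calG=\{g\in\FF\mid g\text{ is tame, and }g\in H_B\text{ and }\norm{f_{g,B,u}}\geq c_1\text{ for some }B\}
\]
contains $1$ with probability at least $c_2$.
\end{lemma}

\begin{proof}
The orthogonal projection of $C(T_S)$ onto $Y_0$ has trace at least $1/2$ and diagonal entries at most $1$. So with probability at least $1/4n$, some edge $e=(1,s)$ has diagonal entry at least $1/4n$. With probability at least $1/8n$, this happens and $1$ is tame.

In that event the functional $x\mapsto x(e)$ on $Y_0$ has norm bounded below by a constant, because the norms of $C(T_S)$ and $C(T_{S'})$ are equivalent. We have $x(e)=\sum_Bx_B(e)$. Boundedly many edges of $T_{S'}$ have paths that cross $e$, so boundedly many blocks contribute. Each contributing block has $1\in H_B$. Now apply Lemma~\ref{lem:arcs}, and take $c_2=1/(8n\abs{\Sigma})$.
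\end{proof}

Apply Lemma~\ref{lem:spread} to all the arcs $I_u$ with $\theta^2=c_2/4n$, obtaining $I$ and the measures $\lambda_u$. From now on $u$ is as in Lemma~\ref{lem:detect}. Call $h\in\FF$ \emph{covered} if $h=g\gamma$ for some $g\in\calG$ and $\gamma\in\supp\lambda_u$. In that case $hI\subseteq gI_u$.

The set $\calG$ is a factor of iid. So if the random variable $\sum_\gamma\lambda_u(\gamma)1_\calG(\gamma^{-1})$ has mean $\beta\geq c_2$, then it has variance at most $\theta^2\beta$. By Chebyshev's inequality,
\begin{equation}\label{eq:covered}
\operatorname{Prob}(1\text{ is not covered})\leq1/4n.
\end{equation}
This event is independent of the cuts of $\sigma$.

\subsection{Pieces}

The \emph{cut points} of an arc $hI\subset T_1$ are the terminal vertices of its cut edges. A \emph{piece} of $hI$ is a subarc between two consecutive cut points. All edges of a piece belong to one block of $\sigma$.

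For each $s\in S$, apply indecomposability to an arc that overlaps both $I$ and $sI$. This gives a sequence $1=h_0,h_1,\dots,h_l=s$ such that each $h_{i-1}I\cap h_iI$ is an arc. Let $k$ be a large integer. Call an edge $e=(g,gs)$ of $T_S$ \emph{defective} if some overlap $gh_{i-1}I\cap gh_iI$ in $T_1$ has no cut edge, or if some $gh_iI$ has more than $k$ cut edges.

Let $z(g)$ be the first cut point of $gI$, or its initial vertex if it has no cut point. Let $\omega(e)$ be the 1--chain $[z(g),z(gs)]$ in $T_1$. For every cycle $x$ we have
\begin{equation}\label{eq:expand}
x=\sum_{e\subset T_S}x(e)\,\omega(e)\quad\text{in }C(T_1),
\end{equation}
because the correction terms $[g,z(g)]$ cancel when $\bd x=0$.

The path $\omega(e)$ lies in a fixed subtree with $O(a)$ edges. So the number of blocks that it meets has second moment $O(1+p_*^2)$. The probability that some overlap is uncut decays exponentially in $p_*$. By the Cauchy--Schwarz inequality we can choose $p_*$, and then $k$, so that
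\begin{equation}\label{eq:defective}
\text{the expected number of pairs $(e,A)$ with $e=(1,s)$ defective and $1_A\omega(e)\neq0$ is at most }\tfrac14.
\end{equation}
Here $1_A$ denotes restriction to the edges that belong to $A$.

Let $\calP$ be the set of pairs $(h,\pi)$, where $hI$ has at most $k$ cut edges and $\pi$ is a piece of $hI$. We regard $\ell^2(\calP)$ as a random subspace of $L^2(\FF)^k$. Define
\[
\ev\colon C(T_1)\to\ell^2(\calP),\qquad(\ev y)(h,\pi)=\I{y,\pi}.
\]
If $e$ is not defective, we can travel from $z(g)$ to $z(gs)$ along the arcs $gh_iI$, changing arcs at the terminal vertex of the first cut edge of each overlap. This expresses $\omega(e)$ as a signed sum of boundedly many pieces. Let $\chi(e)\in\ell^2(\calP)$ be the vector of coefficients. For defective $e$, set $\chi(e)=0$. Each element of $\calP$ is used by boundedly many edges, so $\chi\colon C(T_S)\to\ell^2(\calP)$ has norm bounded by a constant.

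Let $N\subseteq C(T_1)$ consist of the $y\in Y^\perp$ that are orthogonal to $1_A\omega(e)$ for all defective $e$ and all $A$. By \eqref{eq:defective}, $\dim N\geq n-3/2$. If $y\in N$ and $\ev y=0$, then $y$ is orthogonal to all cycles by \eqref{eq:expand}. So such $y$ form a subspace of dimension at most $1$. Let $Q$ be the projection onto $\ev N$. As $n\geq3$, we get $\tr Q\geq1/2$.

\begin{lemma}\label{lem:mass}
The pairs $(h,\pi)$ with $h$ covered contribute at least $1/4$ to $\tr Q$.
\end{lemma}

\begin{proof}
Let $\Pi\geq Q$ be the projection onto the whole image of $\ev$. It has trace at most $n$ and depends only on the cuts of $\sigma$. By \eqref{eq:covered} and independence, the pairs with $h$ not covered contribute at most $1/4$ to $\tr\Pi$, and hence to $\tr Q$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gap}}

Let $1_A$ and $\sigma$ also act diagonally on $\ell^2(\calP)$, through the block of each piece. Define operators $Y_0\to\ell^2(\calP)$ by
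\[
R_{AB}\,x=1_A\,\chi(x_B),\qquad Rx=\sigma\chi(\tau x)=\sum_{A,B}\sigma_A\tau_BR_{AB}\,x.
\]
The norm of $R$ is bounded by a constant $c_3$. By \eqref{eq:expand} and the definition of $N$, for $x\in Y_0$ and $y\in N$ we have
\begin{equation}\label{eq:pairing}
\I{R_{AB}\,x,\ev y}=\I{1_Ax_B,y},\qquad\I{Rx,\ev y}=\I{\sigma\tau x,y}.
\end{equation}
Thus $QRx=0$ whenever $\sigma\tau x\in Y$. Hence $\rk(QRP)\leq\delta_{\sigma\tau}(Y)$, and by \eqref{eq:op}
\begin{equation}\label{eq:upper}
\norm{QRP}_2^2\leq c_3^2\bigl(\delta_\sigma(Y)+\delta_\tau(Y)\bigr).
\end{equation}

We now bound the left side from below. Condition on $Y$ and on all the cuts. Then $P$, $Q$ and the $R_{AB}$ are determined, while the products $\sigma_A\tau_B$ are orthonormal. By Bessel's inequality, for each edge $e$ of $T_{S'}$ the conditional expectation of $\norm{QRPe}^2$ is at least $\sum_{A,B}\norm{QR_{AB}Pe}^2$.

Let $v=(h,\pi)\in\calP$ with $h$ covered. Choose equivariantly an expression $h=g\gamma$ as in the definition, and a block $B=B(v)$ witnessing $g\in\calG$. Let $A=A(v)$ be the block of $\pi$. The subtree $K_B$ contains $gI_u\supseteq hI$ and does not branch along it. Since $\pi$ ends at cut points of $hI$, the edges of $K_B$ that belong to $A$ are exactly those of $\pi$. So $1_Ax_B=\pm f_{g,B,u}(x)\,\pi$. By \eqref{eq:pairing}, $QR_{AB}\,x=\pm f_{g,B,u}(x)\,Qv$, where $v$ is viewed as a basis vector. Therefore
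\begin{equation}\label{eq:rankone}
\sum_{e\subset T_{S'}}\norm{QR_{A(v)B(v)}Pe}^2\geq c_1^2\I{Qv,v}.
\end{equation}

The pair $(A,B)$ determines $\pi$, and the vertex $g\in H_B$ is tame and within $(n+1)a$ of $\pi$. By \eqref{eq:tame}, the map $v\mapsto(A(v),B(v))$ is at most $c_4$--to--one, where $c_4=\abs{\Sigma}\max_u\abs{\supp\lambda_u}$. So $c_4\norm{QRP}_2^2$ is at least the expected sum of $\norm{QR_{A(v)B(v)}Pe}^2$ over the edges $e$ that start at $1$ and all covered $v$. By equivariance, we may instead sum over all $e$ and over the covered $v$ of the form $(1,\pi)$. Now \eqref{eq:rankone} and Lemma~\ref{lem:mass} give
\[
\norm{QRP}_2^2\geq c_1^2/4c_4.
\]
Together with \eqref{eq:upper}, this proves the proposition with $\epsilon=c_1^2/(4c_3^2c_4)$.\qed

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

We first prove a statement about an arbitrary pair of rose trees. For $U\subseteq\overline{CV}\times\overline{CV}$, call $\alpha\in\Out(\FF)$ a \emph{$U$--window} for $(T_0,T_1)$ if $(\alpha^{-1}T_0,\alpha^{-1}T_1)\in U$.

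\begin{theorem}\label{th:windows}
Let $T_-$ and $T_+$ be free arational trees that represent distinct points of $\bd\calF$. There are an open neighborhood $U$ of $(T_-,T_+)$ and a $K$ such that any two based rose trees $T_0$ and $T_1$ have at most $K(W(T_0,T_1)+1)$ $U$--windows.
\end{theorem}

\begin{proof}
Take $q$, $p_*$ and $\epsilon$ from Proposition~\ref{prop:gap}. Using \ref{t:short}, choose a basis $S''$, and then $\eta>0$, so that
\[
q\sum_{s\in S''}d(o_-,so_-)<\epsilon/16,\qquad\eta\sum_{s\in S''}d(o_+,so_+)<\epsilon/16.
\]
Let $U$ be the projectivization of a neighborhood of $(T_-,T_+)$. We take the neighborhood so small that Proposition~\ref{prop:gap} applies, that these two inequalities hold for $b^{-1}T_0$ and $a^{-1}T_1$, and that
\[
2q/b\leq\epsilon/16,\qquad2n(\eta+2p_*)/a\leq1/8.
\]

Fix a finite set of windows $\alpha$, with scales $(b_\alpha,a_\alpha)$. Run the process of Section~\ref{subsec:heights} with $p$ so small that Lemma~\ref{lem:dimension} applies and $pa_\alpha\leq\min\{\eta,p_*\}$ for each $\alpha$. Set
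\[
j_\alpha=\lfloor\eta/pa_\alpha\rfloor,\qquad m_\alpha=\lceil p_*/pa_\alpha\rceil,\qquad\Delta_\alpha=\sum_{j_\alpha\leq j<j_\alpha+m_\alpha}\bE d_j.
\]
We claim that $\Delta_\alpha\geq\epsilon/4$. The subspaces $Z_j\subseteq C(T_1)$ do not depend on base vertices, or on renaming the elements of $\FF$ by an automorphism. So we may assume that $\alpha=1$ and choose base vertices as in Section~\ref{subsec:windows}. Write $(b,a)$ for the scales. Let $\tau$ be a sign operator on $T_0$ of intensity $q/b$, independent of the process.

\medskip\noindent\textbf{Before the window.}
Let $\tau'$ and $\sigma_j'$ be the roundings of $\tau$ and $\sigma_j$ to $S''$. They commute. By \eqref{eq:round},
\[
\rk(\tau-\tau')\leq\epsilon/16,\qquad\sum_{j<j_\alpha}\rk(\sigma_j-\sigma_j')\leq\epsilon/16.
\]
The cycles in $Z_0$ that vanish on the cut edges of $\tau$ form a $\tau$--invariant subspace of codimension at most $2q/b$. Hence $\delta_{\tau'}(Z_0)\leq\epsilon/8$. By \eqref{eq:lip} and commutativity,
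\[
\delta_{\tau'}(\sigma_jZ_j)\leq\delta_{\tau'}(\sigma_j'Z_j)+2\rk(\sigma_j-\sigma_j')=\delta_{\tau'}(Z_j)+2\rk(\sigma_j-\sigma_j').
\]
So \eqref{eq:sub} gives $\bE\delta_{\tau'}(Z_{j+1})\leq\bE\delta_{\tau'}(Z_j)+\rk(\sigma_j-\sigma_j')$. Summing, and returning from $\tau'$ to $\tau$, we obtain
\[
\bE\delta_\tau(Z_{j_\alpha})\leq\epsilon/4.
\]

\medskip\noindent\textbf{During the window.}
Choose $j$ with $j_\alpha\leq j<j_\alpha+m_\alpha$ and $m_\alpha\bE d_j\leq\Delta_\alpha$. Let $\sigma$ be a product of $m_\alpha$ new independent sign operators of intensity $p$ on $T_1$. Its intensity lies between $p_*/a$ and $2p_*/a$. By \eqref{eq:op} and \eqref{eq:lip},
\[
\bE\delta_\sigma(Z_j)\leq\Delta_\alpha,\qquad\bE\delta_\tau(Z_j)\leq\epsilon/4+\Delta_\alpha.
\]
The boundary of any element of $Z_j$ is supported on the endpoints of the edges cut so far. Thus $\dim\bd Z_j\leq2njp\leq1/8$. By Lemma~\ref{lem:dimension}, Proposition~\ref{prop:gap} applies to $Z_j$ with probability at least $3/4$ over the coins. Hence $3\epsilon/4\leq\epsilon/4+2\Delta_\alpha$, which proves the claim.

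\medskip\noindent\textbf{Summing over windows.}
Fix $j$ and consider the windows with $j_\alpha\leq j<j_\alpha+m_\alpha$. They satisfy $\eta/2\leq jpa_\alpha\leq\eta+2p_*$. So their scales $a_\alpha$ differ by a factor of at most $\kappa=2(\eta+2p_*)/\eta$. Among them, let $\beta$ minimize $b_\beta$. For any other such $\alpha$ and any $g\in\FF$, inequality \eqref{eq:cyclic} gives
\[
\norm{g}_{\alpha T_S}\leq C\bigl(\norm{g}_{T_0}/b_\beta+\kappa\norm{g}_{T_1}/a_\beta\bigr)\leq C(1+\kappa)\norm{g}_{\beta T_S}.
\]
Only finitely many outer automorphisms stretch all conjugacy classes by at most a given factor. So each $j$ lies in at most $M$ of the intervals, where $M$ does not depend on $T_0$ and $T_1$. The number of windows is therefore at most $(4M/\epsilon)\sum_j\bE d_j$. Proposition~\ref{prop:height} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\xi_-\neq\xi_+$ be free points. Let $E_\pm\subset\overline{CV}$ be the set of accumulation points of sequences of rose trees whose projections converge to $\xi_\pm$. A diagonal argument shows that $E_\pm$ is closed. By \ref{t:boundary}, it consists of free arational trees that represent $\xi_\pm$. Cover $E_-\times E_+$ by finitely many of the neighborhoods from Theorem~\ref{th:windows}. The conclusion of that theorem then holds for their union $U$, with some constant $K$.

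As $\overline{CV}$ is compact, there are open neighborhoods $V_\pm$ of $\xi_\pm$ in $\calF\cup\bd\calF$ such that every pair of rose trees that projects into $V_-\times V_+$ lies in $U$. Let $V=(V_-\times V_+)\cap(\bd\calF\times\bd\calF)$.

Let $\phi=[\Phi]$ be fully irreducible, and let $\alpha_1,\dots,\alpha_m$ represent distinct cosets counted by $N_V(\phi)$. There is a $j_0$ such that $\alpha_i^{-1}\phi^{\pm j}T_S$ projects into $V_\pm$ for all $i$ and all $j\geq j_0$. Then the elements $\phi^j\alpha_i$ with $j_0\leq j\leq k-j_0$ are distinct $U$--windows for $(T_S,\phi^kT_S)$. Hence
\[
m(k-2j_0)\leq K\bigl(W(T_S,T_{\Phi^k(S)})+1\bigr).
\]
Divide by $k$ and apply Proposition~\ref{prop:formula} to get $-\rho^{(2)}(G_\phi)\geq m/K$.
\end{proof}

\section{Applying the lower bound}\label{sec:apply}

In this final section we count crossings in two situations. In both, $\psi$ is atoroidal and fully irreducible, and $V=V_-\times V_+$ is a neighborhood of $\xi(\psi)$ given by Theorem~\ref{th:main}. Gromov products are based at a vertex $o\in\calF$.

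\subsection{Random free-by-cyclic groups}

We use two results of Maher--Tiozzo \cite[Theorems~1.1 and~1.4]{MT18}. First, $w_mo$ converges almost surely to a point of $\bd\calF$ whose law is non-atomic. Second, there is an $L>0$ such that $\ell_\calF(w_m)\geq Lm$ with probability tending to $1$.

\begin{proof}[Proof of Theorem~\ref{th:random}]
By Proposition~\ref{prop:formula}, $-\rho^{(2)}(G_\phi)$ is at most a constant times the word length of $\phi$. So the upper bound follows from the law of large numbers.

For the lower bound, take $\psi$ in the group generated by $\supp\mu$. Extend the increments $g_i=w_{i-1}^{-1}w_i$ to an independent sequence indexed by $\ZZ$, and let $\zeta=(\zeta_-,\zeta_+)$ be the limits of $w_io$ as $i\to-\infty$ and $i\to+\infty$. These two points are independent. The law of each is non-atomic and dominates a positive multiple of its translate by any power of $\psi$. North-south dynamics now shows that $\zeta\in V$ with positive probability.

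Let $\mathcal{E}_i$ be the event that $w_i^{-1}\zeta\in V$ and that the walk visits $w_i$ at most $M$ times. The walk is transient, so for a suitable $M$ these stationary events have probability $\beta>0$. Fix a small $\kappa>0$ and consider the indices $i\in[m/2,m/2+\kappa m]$. By the ergodic theorem, with probability tending to $1$, at least $\beta\kappa m/2$ of them satisfy $\mathcal{E}_i$.

Put $u_i=w_i^{-1}w_mw_i=g_{i+1}\cdots g_mg_1\cdots g_i$. It has the same law as $w_m$. We claim that the Gromov products $(\xi_\pm(u_i)\cdot w_i^{-1}\zeta_\pm)$ tend to infinity in probability, uniformly in $i$. Fix $r$. Both $u_io$ and $w_i^{-1}\zeta_+$ are reached by a $\mu$--random walk whose first steps are $g_{i+1},\dots,g_{i+r}$. By almost sure convergence, if $r$ is large then with probability close to $1$ both have large Gromov product with $g_{i+1}\cdots g_{i+r}o$. This holds uniformly for large $m$. Also $(u_io\cdot\xi_+(u_i))\geq\ell_\calF(u_i)-O(1)$. This proves the claim for $\xi_+$, and the reflected walk gives it for $\xi_-$.

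Since $V$ is open, the probability that $\mathcal{E}_i$ holds but $w_i^{-1}\xi(w_m)=\xi(u_i)\notin V$ tends to $0$ uniformly in $i$. By Markov's inequality, with probability tending to $1$ there are at least $\beta\kappa m/4$ indices that satisfy both $\mathcal{E}_i$ and $w_i^{-1}\xi(w_m)\in V$.

It remains to count cosets. If $w_j=w_m^kw_i$ with $k\neq0$, then $d(w_io,w_jo)\geq\ell_\calF(w_m)\geq Lm$. If $\kappa$ is small, the law of large numbers for the step lengths rules this out within our interval, with probability tending to $1$. So each coset arises from at most $M$ of our indices, and $N_V(w_m)\geq\beta\kappa m/4M$. Apply Theorem~\ref{th:main}.
\end{proof}

\subsection{Products with Dehn twists}

\begin{proof}[Proof of Theorem~\ref{th:twist}]
Let $o$ be the class of $\I{s_2}$, which is fixed by $D$. We first show that $(\xi_-(\psi)\cdot D^l\xi_+(\psi))$ is bounded for $\abs l$ large. Otherwise $D^{l_j}\xi_+(\psi)\to\xi_-(\psi)$ along a sequence of distinct exponents. Then for every $k$, infinitely many elements $D^{l_j-l_{j'}}$ fix $o$ and move $\psi^ko$ by an amount bounded independently of $k$. This contradicts the WPD property of $\psi$ \cite[Theorem~9.3]{BF14}.

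By the local-to-global principle, for $N$ large the periodic path in $\calF$ spelled by the word $\phi$ is a uniform quasi-geodesic. So $\phi$ is fully irreducible, and $\ell_\calF(\phi)$ is comparable to $\sum k_i$. Moreover there is an $N_0$, independent of $N$ and $\phi$, such that every prefix
\[
\alpha=\psi^{k_1}D^{l_1}\cdots D^{l_{i-1}}\psi^j\qquad\text{with }N_0\leq j\leq k_i-N_0
\]
satisfies $\alpha^{-1}\xi(\phi)\in V$. As the path is a quasi-geodesic, boundedly many of these prefixes lie in any one coset of $\I\phi$. Taking $N\geq4N_0$, Theorem~\ref{th:main} gives the lower bound.

The Fox Jacobian of $D^l$ differs from the identity in a single entry, $s_1(1-s_2^l)/(1-s_2)$. The function $\log(1+2/\abs{1-z})$ is integrable on the unit circle, so $W(D^lT_S,T_S)$ is bounded independently of $l$. Proposition~\ref{prop:formula} gives the upper bound.
\end{proof}

\subsection{What remains}

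The constant in Theorem~\ref{th:main} depends on $V$. We have not shown that $-\rho^{(2)}(G_\phi)\geq c(n)\,\ell_\calF(\phi)$ for all $\phi$. By our method, this would require a version of Proposition~\ref{prop:gap} that is uniform in the thin part of Outer space. Nor have we shown that $-\rho^{(2)}(G_{w_m})/m$ converges, as it does for surfaces \cite{Viaggi21}.

\end{document}
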